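\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rp}{\mathrm{rp}}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathtt{b}}
\newcommand{\tc}{\mathtt{c}}

\title{Bit catastrophes for RePair}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
RePair compresses a word by repeatedly replacing a most frequent pair of adjacent symbols with a new symbol. We ask how much one edit of the input can increase the size of the output, and how much larger than a smallest grammar the output can be. For the first quantity, no nontrivial lower bound seems to be known. For the second, the known bounds are $\Omega(\log n/\log\log n)$ and $O((n/\log n)^{2/3})$, where $n$ is the length of the word.

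We construct words on which one insertion, deletion or substitution multiplies the output size by $2^{\Omega(\sqrt{\log n})}$. They give the same lower bound for the approximation ratio.

We then prove that the output is never more than $2^{O((\log n)^{2/3}(\log\log n)^{1/3})}$ times larger than a smallest grammar. Hence both quantities grow faster than every power of $\log n$ and more slowly than every power of $n$. The results hold for every way of breaking ties.
\end{abstract}

\section{Introduction}

RePair~\cite{LM00} builds a grammar for a word $w$ by replacing a most frequent pair of adjacent symbols with a new symbol, until no pair is repeated. It is one of the most successful grammar-based compressors in practice. Under the name byte pair encoding~\cite{Gage94}, essentially the same procedure is used to build vocabularies for language models~\cite{SHB16}. We write $\rp(w)$ for the size of its output and $g(w)$ for the size of a smallest grammar for $w$.

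Charikar et al.~\cite{CLL05} began the study of the \emph{approximation ratio} of RePair, the maximum of $\rp(w)/g(w)$ over words of length at most $n$. They placed it between $\Omega(\sqrt{\log n})$ and $O((n/\log n)^{2/3})$. Bannai et al.~\cite{BHH21} raised the lower bound to $\Omega(\log n/\log\log n)$. These are the best bounds we know of. They leave open whether RePair is a polylogarithmic approximation, and also whether it can lose a polynomial factor.

Lagarde and Perifel~\cite{LP18} showed that one added character can increase the output of LZ78 by a polynomial factor. Akagi et al.~\cite{AFI23} called the largest factor caused by one edit the \emph{sensitivity} of a compressor, and proposed three classes: constant, polylogarithmic and polynomial sensitivity. Much has since been learned about the Lempel--Ziv family and related measures~\cite{FSNI25,BFG26,SF26}. For RePair, the table in~\cite{AFI23} has the upper bound $O((n/\log n)^{2/3})$ and no lower bound.

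We show that the approximation ratio and the sensitivity of RePair both lie between
\[
2^{\Omega(\sqrt{\log n})}\qquad\text{and}\qquad 2^{O\left((\log n)^{2/3}(\log\log n)^{1/3}\right)} .
\]
Thus RePair is not a polylogarithmic approximation, it never loses a polynomial factor, and it belongs to none of the three classes. The two exponents do not match, and our lower bound uses an alphabet of size $n^{o(1)}$, whereas that of~\cite{BHH21} uses a binary one.

The lower bound starts from an idea of Giuliani et al.~\cite{GIL24}. To increase the number of runs of the Burrows--Wheeler Transform, they build a word from a staircase of blocks of increasing length. One edit then makes the same small shift in many ranges of the transform at once, and each shift creates new runs. Our staircase consists of suffixes of increasing length. One edit shifts the pairing of letters by one position in all of them. Before the shift, RePair parses the suffixes consistently. After it, each is cut into blocks at its own offset, and the blocks can no longer be shared. Cutting at many offsets is also what makes the Bisection algorithm fail~\cite{CLL05,BHH21}.

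In this construction, each doubling of the number of offsets uses up a large factor of frequency. The upper bound shows that such a cost is unavoidable. Two occurrences of a factor can be parsed differently only through a chain of replacements that enters from outside. A long chain leaves rare pairs behind, and these shield the factor until the frequencies have dropped considerably. Tracking how far the context reaches into a nonterminal is an idea from recompression~\cite{Jez15}, and frequency thresholds were used to analyse RePair in~\cite{NR08}.

\section{Preliminaries}

\subsection{Basics on words and grammars}

Positions in a word are numbered from $1$, and logarithms are binary. A \emph{run} is a maximal factor consisting of equal symbols. A \emph{grammar} for $w$ is a context-free grammar with one rule per nonterminal that generates only $w$. Its size is the total length of its right-hand sides. In particular, $w$ has at most $g(w)$ distinct letters. An \emph{edit} is the insertion, deletion or substitution of one letter. We use two published results.

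\begin{proposition}[\cite{Ryt03}]\label{p:rytter}
Every word $w$ of length $n\ge2$ has a grammar with $O(g(w)\log n)$ nonterminals whose derivation tree is binary and has height $O(\log n)$.
\end{proposition}

\begin{proposition}[\cite{AFI23}]\label{p:gsens}
If $w'$ is obtained from $w$ by one edit, then $g(w')\le 2g(w)$.
\end{proposition}

\subsection{RePair}

The \emph{frequency} of a pair $BC$ is its maximum number of non-overlapping occurrences. RePair keeps a \emph{current word}, initially $w$, and works in \emph{rounds}. A round chooses a pair $BC$ of maximum frequency $f\ge2$, creates a symbol $X$ with children $B$ and $C$, and replaces the occurrences of $BC$ by $X$, greedily from left to right. We call $f$ the frequency of the round, and we call the round a \emph{square round} if $B=C$. RePair stops when no pair has frequency at least $2$. Then $\rp(w)$ is twice the number of rounds plus the length of the final word. Ties may be broken in any way.

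A \emph{gap} is the place between two consecutive letters of $w$. It is \emph{alive} if it separates two symbols of the current word, and these two symbols form its \emph{pair}. The round that joins them \emph{kills} the gap. The two ends of $w$ are regarded as always alive.

The following facts are elementary. For the third, compare~\cite{BM23}.

\begin{lemma}\label{l:basic}
\leavevmode
\begin{enumerate}
\item[(1)] The frequencies of the rounds do not increase. A round of frequency $f$ kills $f$ gaps. If the maximum frequency is $f$, then $BC$ is the pair of at most $f$ gaps when $B\ne C$, and of at most $2f$ gaps when $B=C$.
\item[(2)] Two gaps that have the same pair had the same pair at every earlier time.
\item[(3)] (Locality.) Two occurrences of a factor of the current word are parsed identically for as long as both ends of both occurrences stay alive.
\item[(4)] Let $B^k$ be a factor of the current word. At any later time, at most $\log n+2$ of its gaps, including its two ends, are alive and separate different symbols.
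\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each pair created in a round contains the new symbol, which occurs $f$ times. A run of length $k$ has $k-1\le2\lfloor k/2\rfloor$ inner gaps.

(2) A symbol determines its derivation tree and the round that created each node.

(3) Only a square round whose run crosses the left end needs comment. Since that end is not killed, the greedy pairing starts afresh there.

(4) The symbols lying entirely inside the factor always consist of a block of equal symbols followed by some further symbols. Only a square round applied to the block can increase the number of further symbols. It adds at most one and at least halves the block. So there are at most $\log n$ further symbols.
\end{proof}

In~\cite{CLL05,BHH21}, a round replaces a longest most frequent word $\gamma$ in all right-hand sides. The next observation, which is close to the analysis in~\cite{FTN20}, shows that our results cover this formulation too.

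\begin{observation}
Every execution of that formulation can be simulated by an execution as defined above, and the two output sizes differ by a factor of at most $2$.
\end{observation}

\begin{proof}
If $\gamma$ has the maximum frequency $f$, then each pair in $\gamma$ has frequency $1$ within $\gamma$ and no occurrence left after the replacement. So the right-hand side $\gamma$ plays no further role. If $\gamma$ contains two different adjacent symbols, join them and then attach the other symbols of $\gamma$ one at a time. Otherwise $\gamma=BB$, or $\gamma=BBB$ and all runs of $B$ have length $1$ or $3$. In these cases replace $BB$ first. Either way, $|\gamma|-1$ rounds of frequency $f$ give the same current word.
\end{proof}

\section{Increasing the size by a $2^{\Omega(\sqrt{\log n})}$ factor}\label{s:lower}

We first describe a list of replacements and a family of words built around it. We then show that RePair must follow the list, except that the order of the first two replacements is decided by a short control word. Finally we compare the two outcomes.

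\subsection{The words $w_h(z)$}

Let $h\ge2$ and $M=2^h$. For $1\le\alpha,\beta\le M$, let $W_{\alpha\beta}$ be the word of length $M^2$ whose $i$th letter is
\[
(i,\alpha)\ \text{ if $i$ is an odd multiple of $M$},\qquad
(i,\beta)\ \text{ if $i$ is an even multiple of $M$},\qquad
(i,0)\ \text{ otherwise}.
\]
A \emph{window} of level $j$ at position $i$ is a word $W_{\alpha\beta}[i..i+2^j-1]$. It is \emph{aligned} if $i\equiv1\pmod{2^j}$. We \emph{select}
\begin{itemize}
\item all windows of level $1$,
\item the windows of levels $2,\dots,h$ at even positions, and
\item the aligned windows of levels $2,\dots,2h$.
\end{itemize}
Each half of a selected window is a selected window or a letter.

Let $\ta,\tb,\tc$ be three more letters, and define a list $u_1,\dots,u_Q$ as follows. It starts with $u_1=\ta\tb$, $u_2=\tb\tc$ and the words $\tc\,(i,0)$ for odd $i<M$. We assign level $1$ to all of these. The selected windows follow, sorted by level and then by position. \emph{Replacing $u_k$} means replacing the pair formed by the symbols for its two halves.

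A window of level at most $h$ contains at most one multiple of $M$, so each such level has at most $M^3$ windows. The higher levels together have at most $M^3$ selected windows. Hence $Q=O(hM^3)$.

\begin{definition}
Let $z$ be a word over $\{\ta,\tb,\tc\}$ of length at most $6$. The word $w_h(z)$ consists of the following parts, in this order, with a fresh separator letter between any two consecutive ones:
\begin{enumerate}
\item the \emph{gadgets} $(u_k\#_k)^{e_k}u_k$ for $k=1,\dots,Q$, where the $\#_k$ are fresh letters;
\item the \emph{staircase words} $\ta\tb\tc\,W_{\alpha\beta}[i..M^2]$, for all $\alpha,\beta$ and all odd $i<M$;
\item the \emph{control word} $z$.
\end{enumerate}
The exponents are defined from the last level to the first. Let $N_j$ be one more than the length of everything after the gadgets of level $j$, with $z$ counted as having length $6$. If $u_k$ has level $j$, then $e_k=(Q+1-\max(k,2))\,N_j$.
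\end{definition}

\begin{observation}\label{o:length}
The length of $w_h(z)$ is $2^{\Theta(h^2)}$.
\end{observation}

\begin{proof}
We have $N_{2h}=M^{O(1)}$. Each of the $2h$ levels multiplies the length by at most $M^{O(1)}$. Each of the first $h$ levels has at least $M$ gadgets, so it multiplies the length by at least $M$.
\end{proof}

\subsection{Characterizing the execution on $w_h(z)$}

\begin{lemma}\label{l:list}
Take a factor of $W_{\alpha\beta}$ that starts at position $i$, and replace in it the selected windows of levels $1,\dots,j$ in the order of the list.
\begin{enumerate}
\item[(a)] If $i$ is even and $j\le h$, the result starts with the windows of level $j$ at positions $i$, $i+2^j$, $i+2\cdot2^j,\dots$, as many as fit. The levels above $h$ change nothing.
\item[(b)] If $i$ is odd and the factor ends at a multiple of $2^j$, the result consists of at most $j$ symbols followed by aligned windows of level $j$. If $i\equiv1\pmod{2^j}$, only the aligned windows are present.
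\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $j$. In (a), each level is treated from left to right. The first two symbols are joined first, which destroys the pair formed by the second and third. The third and fourth are joined next, and so on. All symbols start at even positions, so no aligned window of level at least $2$ can be formed.

In (b), level $1$ is treated in the same way. From then on all symbols start at odd positions, so only aligned windows can be formed. Level $j$ joins all the windows of level $j-1$, except possibly the first.
\end{proof}

A gadget is \emph{finished} once it has the form $(X\#_k)^{e_k}X$. From then on, every repeated pair in it involves $\#_k$ or a symbol derived from $\#_k$, so the rounds acting on it affect nothing else. The first such round turns it into $Y^{e_k}X$ or $XY^{e_k}$, and the others are square rounds, each halving the remaining run. Thus a finished gadget contributes $O(\log e_k)=O(h^2)$ to the output.

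\begin{lemma}\label{l:force}
Disregard the rounds that act on finished gadgets. Then RePair starts by replacing $u_1$ and $u_2$ in some order, and continues with $u_3,\dots,u_Q$ in this order.
\end{lemma}

\begin{proof}
Let $k\ge3$, let $u_k$ have level $j$, and suppose that $u_1,\dots,u_{k-1}$ have been replaced. By Lemma~\ref{l:list}, each gadget of level $j$ with index $k'\ge k$ now has the form $(BC\#_{k'})^{e_{k'}}BC$, where $B$ and $C$ are the halves of $u_{k'}$. So the pair for $u_k$ has frequency at least $e_k+1$.

Consider any other pair that does not belong to a finished gadget. If it contains $\#_k$, its frequency is at most $e_k$. Otherwise it occurs in at most one gadget of level $j$, and at most $e_k-N_j+1$ times there. It occurs at most $N_j-1$ times after these gadgets. So its frequency is again at most $e_k$, and $u_k$ is replaced next.

For $u_1$ and $u_2$ we have $e_1=e_2$. By the same count, each has frequency above $e_1$ until it is replaced, while all other pairs have frequency at most $e_1$.
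\end{proof}

\begin{proposition}\label{p:two}
If RePair replaces $\tb\tc$ before $\ta\tb$, then $\rp(w_h(z))=O(h^3M^3)$. Otherwise $\rp(w_h(z))\ge M^3(M-2)/2$.
\end{proposition}

\begin{proof}
Suppose $\tb\tc$ comes first. In a staircase word, $\tc$ is then no longer available, and the windows are replaced from the odd position $i$ onwards. By Lemma~\ref{l:list}(b), each of the $M^3/2$ staircase words has $O(h)$ symbols after the list has been processed. Each later round outside the gadgets removes at least two symbols and adds $2$ to the size. The output therefore has size $O(Qh^2+hM^3)=O(h^3M^3)$.

Suppose $\ta\tb$ comes first. In each staircase word, $\tc$ is then joined to $(i,0)$, and the windows are replaced from the even position $i+1\le M$ onwards. By Lemma~\ref{l:list}(a), the word ends up with at least $M-1$ consecutive windows of level $h$. Two adjacent ones contain an odd and an even multiple of $M$, so they determine $\alpha$ and $\beta$. Their positions modulo $M$ determine $i$. Hence each of these $M^3(M-2)/2$ pairs occurs only once in the current word. By Lemma~\ref{l:basic}(2), their gaps are never killed.
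\end{proof}

\subsection{The execution after an edit operation}

\begin{theorem}\label{t:lower}
For every way of breaking ties and each of the three kinds of edit, there are words $w,w'$ of length at most $n$ such that $w'$ is obtained from $w$ by one edit of that kind and
\[
\rp(w')/\rp(w)\ge2^{\Omega(\sqrt{\log n})}.
\]
The approximation ratio of RePair is also at least $2^{\Omega(\sqrt{\log n})}$.
\end{theorem}

\begin{proof}
Take the largest $h$ for which the words $w_h(z)$ have length at most $n$. By Observation~\ref{o:length}, $h=\Theta(\sqrt{\log n})$. Outside $z$, the pairs $\ta\tb$ and $\tb\tc$ occur equally often. So if one of them occurs more often in $z$, it is replaced first. Consider the following sequences of control words.
\[
\begin{array}{ll}
\text{substitution:}&\tb\tc\tb\to\tb\ta\tb,\\
\text{insertion:}&\tb\tc\tb\tb\to\tb\tc\ta\tb\tb\to\tb\tc\ta\tb\ta\tb,\\
\text{deletion:}&\ta\tb\tc\tb\tc\to\ta\tb\tb\tc\to\ta\tb\tb.
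\end{array}
\]
In each sequence, $\tb\tc$ is replaced first for the first word and $\ta\tb$ for the last. So some single step leads from the first case of Proposition~\ref{p:two} to the second. It multiplies the size by $\Omega(M/h^3)=2^{\Omega(\sqrt{\log n})}$. Finally, $g(w')\le2g(w)\le2\rp(w)$ by Proposition~\ref{p:gsens}.
\end{proof}

\section{No increase by a polynomial factor}\label{s:upper}

Fix a word $w$ of length $n$, with $n$ large, and an execution of RePair on it. Let
\[
m=\lceil(\log n)^{2/3}(\log\log n)^{1/3}\rceil,\qquad\Lambda=(3/2)^m.
\]
For $F=n(2/3)^j$ with $j\ge0$, the \emph{phase} with bound $F$ consists of the rounds whose frequency lies in $(2F/3,F]$. An \emph{epoch} is a sequence of at most $m$ consecutive phases. If its first phase has bound $F$, we put $\theta=F/\Lambda$. Every round of the epoch has frequency above $\theta$.

An alive gap is \emph{light} if at most $\theta$ gaps have its pair. By Lemma~\ref{l:basic}(2), a light gap stays alive until the end of the epoch.

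The main step is Lemma~\ref{l:epoch}. It says that the occurrences of a factor that are not compressed well fall into only $O(m)$ classes, each sharing a gap that survives the epoch. We prove it by studying one phase at a time.

\subsection{The symbols created in one phase}

Fix a phase with bound $F$. From here to the end of Section~\ref{s:many}, a \emph{letter} is a symbol of the current word at the start of the phase, and a \emph{new symbol} is one created during the phase. Derivation trees are considered only down to the letters.

Let $S$ be a word of letters. We compare its occurrences at the start of the phase. For $1\le x<|S|$, gap $x$ of $S$ lies between its $x$th and $(x+1)$th letters. It is \emph{plain} if these letters differ. A \emph{cut} of an occurrence is a gap of $S$ that is alive there at the end of the phase. Lightness also refers to the end of the phase. A run of $S$ \emph{covers} its inner gaps and its two ends.

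\begin{lemma}\label{l:phase}
\leavevmode
\begin{enumerate}
\item[(a)] The gaps between letters $B$ and $C$ are killed by at most one round of the phase if $B\ne C$, and by at most two rounds if $B=C$.
\item[(b)] A new symbol is a child of at most one new symbol, and it appears at most once in the tree of any new symbol. No new symbol spans four equal consecutive letters.
\item[(c)] Suppose that new symbols $Y$ and $Z$, in two occurrences of $S$, both span the same plain gap of $S$. Then one of them is a node in the tree of the other, at the corresponding position.
\end{enumerate}
\end{lemma}

\begin{proof}
Each round kills more than $2F/3$ gaps, and these all had the same pair at the start of the phase. So (a) follows from Lemma~\ref{l:basic}(1).

A new symbol is created at most $F$ times. Two different parents, or two appearances in one tree, would need more than $4F/3$ occurrences of it. It follows that the three gaps between four equal letters in a new symbol would be killed by three different rounds, contrary to (a). This proves (b).

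In (c), the plain gap is killed by the same round in both occurrences, by (a). This creates the same symbol at the same position. By (b), its ancestors in the two occurrences coincide for as long as both exist.
\end{proof}

\subsection{Two occurrences of a factor}

Let $o$ and $o'$ be two occurrences of $S$. A gap of $S$ is \emph{divergent} if, in some round of the phase, it is alive in both beforehand and is killed in exactly one. Every other gap is a common cut or is killed in both by the same round.

\begin{lemma}\label{l:two}
Suppose that $\ell$ gaps of $S$ are light in $o$ or in $o'$. Then the divergent gaps can be covered by at most $\ell+2\Lambda+3$ runs of $S$.
\end{lemma}

\begin{proof}
Let $x_1<\dots<x_p$ be the gaps that are divergent or common cuts. Let $\tau_i$ be the round in which $x_i$ diverges, with $\tau_i=\infty$ for a common cut. Let $f_i$ be the frequency of round $\tau_i$ when it is finite. By locality, $\tau_j\ge\min(\tau_i,\tau_k)$ whenever $i<j<k$. Hence there is an index $q$ with
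\[
\tau_1\le\dots\le\tau_q\ge\dots\ge\tau_p .
\]
Consider a divergent gap $x_i$ with $1<i<q$. Just before round $\tau_{i-1}$, the gaps $x_{i-1},x_i,x_{i+1}$ are alive in both occurrences. By locality, the occurrences agree between $x_{i-1}$ and $x_{i+1}$. So at this moment $x_i$ has the same pair $BC$ in both.

We claim that $B$ starts at $x_{i-1}$. Otherwise let $x<x_i$ be the first alive gap after $x_{i-1}$. It is killed in both occurrences by the same round. This round is later than $\tau_{i-1}$, because round $\tau_{i-1}$ joins the symbol before $x$ to its left neighbour in one occurrence. Since it does so in only one, $x$ has different pairs in $o$ and $o'$ after round $\tau_{i-1}$. This contradicts Lemma~\ref{l:basic}(2) and proves the claim.

\emph{Case $B=C$.} The gap $x_i$ is killed during the phase in one occurrence, so $B$ is a letter by Lemma~\ref{l:phase}(b). Thus $x_i=x_{i-1}+1$, and $x_i$ lies inside a run of $S$. We call $x_i$ a \emph{follower}.

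\emph{Case $B\ne C$.} At the moment considered, at most $f_{i-1}$ gaps have the pair $BC$. Round $\tau_i$ kills $f_i$ of these gaps. Suppose that $f_{i-1}-f_i\le\theta$. Then at most $\theta$ of them remain, and no later round of the epoch can kill any. So $x_i$ is light in the occurrence in which it survives round $\tau_i$. Since the $f_i$ do not increase for $i<q$, the difference $f_{i-1}-f_i$ exceeds $\theta$ for at most $\Lambda$ of these indices.

The divergent gaps with $q<i<p$ are treated symmetrically. So at most $\ell+2\Lambda+3$ divergent gaps are not followers, where the $3$ accounts for $x_1,x_q,x_p$. Each of them, together with the consecutive followers attached to it, is covered by a single run.
\end{proof}

\subsection{Many occurrences of a factor}\label{s:many}

Let $D=\lceil8\Lambda\rceil+15$. An occurrence of $S$ is \emph{cold} if more than $2D+1$ gaps of $S$ are light in it.

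\begin{lemma}\label{l:cold}
There is a set of at most $56$ gaps of $S$ that contains a light gap of every cold occurrence.
\end{lemma}

\begin{proof}
\emph{Step 1: a common cut.} Let $y$ be the largest first cut of a cold occurrence. In that occurrence, one symbol $Y$ spans the first $y$ letters of $S$ and ends at $y$. We claim that every cold occurrence has a cut in $\{y-3,\dots,y\}$. Otherwise it has a cut before $y-3$, and a symbol $Z$ that spans the letters $y-3,\dots,y+1$. By Lemma~\ref{l:phase}(b), one of the gaps $y-3,y-2,y-1$ is plain. But neither of $Y$ and $Z$ contains the other, contrary to Lemma~\ref{l:phase}(c).

So the cold occurrences fall into four classes, each with a common cut $c$. Each occurrence has more than $D$ light gaps on one side of $c$. Fix $c$, and let $\mathcal O$ consist of the occurrences in its class with more than $D$ light gaps before $c$. We show that the last light gap before $c$ takes at most $7$ values on $\mathcal O$. The other side is symmetric, which gives $4\cdot2\cdot7=56$ gaps.

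\emph{Step 2: the spine.} Let $o^*\in\mathcal O$ have the largest first cut, and let $Y^*$ be its symbol that contains the first letter of $S$. The nodes of $Y^*$ containing this letter end at gaps
\[
1=s_0<s_1<\dots<s_k\le c,
\]
where $s_k$ is the first cut of $o^*$. For $j<k$, let $r_j$ be the round that kills $s_j$ in $o^*$. Its left child contains the first $s_j$ letters of $S$. Its right child $Y_j$ extends from $s_j$ to $s_{j+1}$.

Let $o\in\mathcal O$ have a first cut larger than $3$. Its first symbol spans a plain gap, so by Lemma~\ref{l:phase}(c) its first cut is $s_i$ for some $i\ge1$. We need three facts.

\smallskip
(i) \emph{If $i<j<k$, then $s_j$ is divergent for $o$ and $o^*$. If moreover $s_j$ is plain, it is a cut of $o$.}

Round $r_j$ cannot kill $s_j$ in $o$, since the resulting symbol would span the cut $s_i$. If $s_j$ is plain, no other round of the phase can kill it.

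\smallskip
(ii) \emph{If $i\le j<k-1$, and $s_j$ is a cut of $o$ that is not plain, then the next cut of $o$ is $s_{j+1}$.}

Until round $r_j$, the gaps $s_j$ and $c$ are alive in both $o$ and $o^*$. By locality, $Y_j$ is therefore formed in $o$ too. Suppose that a round $r$ of the phase kills $s_{j+1}$ in $o$. Then $Y_j$ is the left child of $r$ and the right child of $r_j$. By Lemma~\ref{l:phase}(b), $Y_j$ is a letter $B$. The left children of $r_j$ and $r_{j+1}$ are not letters, so $r,r_j,r_{j+1}$ are three different rounds. Both $r$ and $r_{j+1}$ kill the gap $s_{j+1}$, so it is not plain. Hence $s_j$ and $s_{j+1}$ both lie between two letters $B$, and three rounds kill such gaps. This contradicts Lemma~\ref{l:phase}(a).

\smallskip
(iii) \emph{If $i\le k-D$, then $o$ has a light gap strictly between $s_{k-D}$ and $s_k$.}

Apply Lemma~\ref{l:two} to $o$ and $o^*$, restricted to the factor between these two gaps. By (i), this factor has at least $D-1$ divergent gaps. It lies inside $Y^*$, so each of its runs covers at most $4$ gaps. Since $D-1>4(2\Lambda+3)$, one of its gaps is light in $o$ or in $o^*$, and $o^*$ has no cut there.

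\smallskip
\emph{Step 3: seven classes.} To each $o\in\mathcal O$ we assign a cut $x$ such that $o$ has a light gap strictly between $x$ and $c$. If the first cut of $o$ is at most $3$, we take it as $x$. Otherwise let $s_i$ be the first cut, and let $j\ge i$ be least such that $s_j$ is plain or $j\ge k-1$. By (ii), the cuts of $o$ up to $s_j$ are exactly $s_i,\dots,s_j$. If $i\le k-D$, we take $x=s_{\min(j,k-D)}$ and use (iii). If $i>k-D$, we take $x=s_j$, which works because $o$ has at most $D$ cuts up to $s_j$.

In every case, $x$ is one of the six gaps $1,2,3,s_{k-D},s_{k-1},s_k$, or $x$ is a plain gap $s_j$ with $j<k$ and the first cut of $o$ exceeds $3$. Two occurrences with the same $x$ agree between $x$ and $c$, so they have the same last light gap before $c$. Now take two occurrences of the last kind, with assigned cuts $x<x'$. By (i), $x'$ is a cut of both. They agree between $x'$ and $c$, and there is a light gap in this range. So they too have the same last light gap before $c$.
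\end{proof}

\subsection{One epoch}

Let $t$ be a time at which a phase starts or the execution ends. A gap is \emph{marked} if, at time $t$, it is alive and separates two different symbols.

\begin{lemma}\label{l:epoch}
There is a number $R=O(m\Lambda\log n)$ with the following property. Let $S$ be a factor of the current word at the start of an epoch that ends no later than $t$. Then there is a set $H$ of at most $56m+1$ gaps of $S$ such that, in every occurrence of $S$ with at least $R$ marked inner gaps, some gap of $H$ is alive at the end of the epoch.
\end{lemma}

\begin{proof}
We go through the phases, keeping a family of occurrences that have not yet been dealt with and a factor on which they all agree. Initially these are all the occurrences in question and $S$ itself. In each phase we add to $H$ the gaps given by Lemma~\ref{l:cold} for the current factor. This deals with the cold occurrences, since light gaps survive the epoch.

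By Lemma~\ref{l:two}, there is an integer $J=O(\Lambda)$ such that, for any two remaining occurrences, the divergent gaps are covered by $J$ runs. Fix a remaining occurrence $o_0$. Let $a$ be its first cut such that its cuts up to and including $a$ cannot be covered by $J$ runs. Define $b$ in the same way from the right.

Let $o$ be any remaining occurrence. Every cut of $o$ is a cut of $o_0$ or is divergent for $o$ and $o_0$. So the cuts of $o$ that do not lie strictly between $a$ and $b$ are covered by $3J+2$ runs. If $a$ or $b$ does not exist, or if $a\ge b$, this applies to all its cuts. Marked gaps are cuts. By Lemma~\ref{l:basic}(4), these runs therefore contain at most $(3J+2)(\log n+2)$ marked gaps of $o$.

Choose $R>m(3J+2)(\log n+2)$. Then in every phase some marked gap of $o$ is left over, so $a$ and $b$ exist and $a<b$. By the choice of $a$ and $b$, the occurrences $o$ and $o_0$ have a common cut at or before $a$, and another at or after $b$. By locality, all remaining occurrences agree between $a$ and $b$ at the end of the phase. This is the factor for the next phase.

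After the last phase, the common factor still has an inner gap, which is alive in all remaining occurrences. We add it to $H$.
\end{proof}

\subsection{The size of the output}

\begin{lemma}\label{l:marked}
Let $f\ge1$ be an upper bound on the frequencies at time $t$. Then at most $K\,g(w)\,f$ gaps are marked, where $K=2^{O(m)}$.
\end{lemma}

\begin{proof}
Divide the phases before $t$ into $E$ epochs, possibly empty, where $E=\Theta(\log n/m)$. Let
\[
d=\lceil(\log n)^{1/3}(\log\log n)^{2/3}\rceil .
\]
Consider the derivation tree of the grammar in Proposition~\ref{p:rytter}. The \emph{cells} of a node are its descendants $d$ levels below it, together with any leaves reached earlier. A node is \emph{dense} if its expansion has at least $R+2$ marked inner gaps. It is \emph{wide} if at least $2E+1$ of its cells are dense.

We first bound the number of wide nodes labelled with a given nonterminal. These nodes are disjoint occurrences of the same factor of $w$. Classify them by the positions $I_1,\dots,I_{2E+1}$ of their first $2E+1$ dense cells, from left to right. This gives at most $2^{d(2E+1)}$ classes. We refine the classes so that, at the start of epoch $e$, the members of a class are parsed identically on an interval that contains $I_e,\dots,I_{2E+2-e}$. This holds for $e=1$.

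In epoch $e$, apply Lemma~\ref{l:epoch} to the common factor between the first and last alive gaps of $I_e$, and likewise in $I_{2E+2-e}$. This splits each class into at most $(56m+1)^2$ classes, each with a common surviving gap in both cells. By locality, the members of a new class agree between these two gaps at the end of the epoch, as required.

At time $t$, the members of a class agree on an interval containing $I_{E+1}$. This cell has a marked gap, so they all contain the same pair of different symbols. Hence a class has at most $f$ members. Summing over the nonterminals, the number of wide nodes is at most
\[
\omega=O(g(w)\log n)\cdot2^{d(2E+1)}(56m+1)^{2E}f .
\]

Now form a tree $\mathcal T$ from the root and the dense nodes whose depth is a multiple of $d$. The children of a node in $\mathcal T$ are its dense cells. This tree has height $O(\log n/d)$. Deleting the edges from wide nodes to their children leaves at most $1+2^d\omega$ components, in which every node has at most $2E$ children. So
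\[
|\mathcal T|\le(1+2^d\omega)\,(2E+1)^{O(\log n/d)} .
\]
Charge each marked gap to the lowest node of $\mathcal T$ that has it as an inner gap. It then lies between two cells of that node or inside a cell that is not dense. So each node is charged at most $2^d(R+2)$ times.

Finally, each of $dE$, $E\log m$, $(\log n/d)\log E$ and $\log R$ is $O(m)$.
\end{proof}

\begin{theorem}\label{t:upper}
For every word $w$ of length $n$ and every way of breaking ties,
\[
\rp(w)\le2^{O\left((\log n)^{2/3}(\log\log n)^{1/3}\right)}\,g(w).
\]
\end{theorem}

\begin{proof}
Consider a nonempty phase with bound $F$. By Lemma~\ref{l:marked}, the current word at its start has at most $Kg(w)F+1$ runs. The inner gaps of one of these runs are killed by at most two rounds of the phase, by Lemma~\ref{l:phase}(a). If such a round is not a square round, it kills at most $\log n+2$ of them, by Lemma~\ref{l:basic}(4). Including the gaps between runs, the non-square rounds of the phase kill $O(Kg(w)F\log n)$ gaps. Each round kills more than $2F/3$ gaps, and there are $O(\log n)$ phases. So there are $O(Kg(w)\log^2n)$ non-square rounds in total.

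Each symbol is the subject of at most one square round. The square rounds thus form chains, in which each round squares the symbol created by the previous one. A chain has length at most $\log n$. It starts at a letter of $w$ or at a symbol created by a non-square round. So there are $O(Kg(w)\log^3n)$ square rounds.

In the final word, every run has length at most $3$. By Lemma~\ref{l:marked} with $f=1$, this word has length $O(Kg(w))$.
\end{proof}

\begin{corollary}
For each kind of edit, the sensitivity of RePair is at least $2^{\Omega(\sqrt{\log n})}$ and at most $2^{O((\log n)^{2/3}(\log\log n)^{1/3})}$.
\end{corollary}

\begin{proof}
The lower bound is Theorem~\ref{t:lower}. For the upper bound, apply Theorem~\ref{t:upper} to the edited word $w'$ and use $g(w')\le2g(w)\le2\rp(w)$.
\end{proof}

\section{Conclusion}

We have shown two results about RePair. First, one edit can multiply the size of its output by $2^{\Omega(\sqrt{\log n})}$, and the output can exceed a smallest grammar by such a factor. Second, neither factor can be more than $2^{O((\log n)^{2/3}(\log\log n)^{1/3})}$. Together they show that the sensitivity and the approximation ratio are superpolylogarithmic and subpolynomial.

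The exact order of growth remains open, and we conjecture that the lower bound is tight. Lemma~\ref{l:epoch} loses only a factor $O(m)$ per epoch. The exponent $2/3$ arises in Lemma~\ref{l:marked}, where we also pay for the positions of two dense cells in every epoch.

It would also be interesting to obtain the lower bound over a fixed alphabet. Finally, both proofs rely on the choice of a most frequent pair. They do not apply to the Greedy algorithm studied in~\cite{CLL05}, which instead chooses the replacement that saves the most space.

\begin{thebibliography}{99}

\bibitem{AFI23}
T.~Akagi, M.~Funakoshi, and S.~Inenaga.
Sensitivity of string compressors and repetitiveness measures.
\emph{Information and Computation} 291:104999, 2023.

\bibitem{BFG26}
H.~Bannai, Y.~Fujie, P.~Guo, S.~Inenaga, Y.~Nakashima, S.~J. Puglisi, and C.~Urbina.
Sensitivity of repetitiveness measures to string reversal.
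In \emph{CPM 2026}, LIPIcs 369, 17:1--17:18.

\bibitem{BHH21}
H.~Bannai, M.~Hirayama, D.~Hucke, S.~Inenaga, A.~Je\.z, M.~Lohrey, and C.~P. Reh.
The smallest grammar problem revisited.
\emph{IEEE Trans. Inf. Theory} 67(1):317--328, 2021.

\bibitem{BM23}
M.~Berglund and B.~van der Merwe.
Formalizing BPE tokenization.
In \emph{NCMA 2023}.

\bibitem{CLL05}
M.~Charikar, E.~Lehman, D.~Liu, R.~Panigrahy, M.~Prabhakaran, A.~Sahai, and A.~Shelat.
The smallest grammar problem.
\emph{IEEE Trans. Inf. Theory} 51(7):2554--2576, 2005.

\bibitem{FSNI25}
Y.~Fujie, H.~Shibata, Y.~Nakashima, and S.~Inenaga.
Tight additive sensitivity on LZ-style compressors and string attractors.
arXiv:2506.22778, 2025.

\bibitem{FTN20}
I.~Furuya, T.~Takagi, Y.~Nakashima, S.~Inenaga, H.~Bannai, and T.~Kida.
Practical grammar compression based on maximal repeats.
\emph{Algorithms} 13(4):103, 2020.

\bibitem{Gage94}
P.~Gage.
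A new algorithm for data compression.
\emph{C Users Journal} 12(2):23--38, 1994.

\bibitem{GIL24}
S.~Giuliani, S.~Inenaga, Zs.~Lipt\'ak, G.~Romana, M.~Sciortino, and C.~Urbina.
Bit catastrophes for the Burrows-Wheeler Transform.
arXiv:2404.10426, 2024.

\bibitem{Jez15}
A.~Je\.z.
Approximation of grammar-based compression via recompression.
\emph{Theoret. Comput. Sci.} 592:115--134, 2015.

\bibitem{LP18}
G.~Lagarde and S.~Perifel.
Lempel-Ziv: a ``one-bit catastrophe'' but not a tragedy.
In \emph{SODA 2018}, 1478--1495.

\bibitem{LM00}
N.~J. Larsson and A.~Moffat.
Off-line dictionary-based compression.
\emph{Proc. IEEE} 88(11):1722--1732, 2000.

\bibitem{NR08}
G.~Navarro and L.~Russo.
Re-Pair achieves high-order entropy.
In \emph{DCC 2008}, 537.

\bibitem{Ryt03}
W.~Rytter.
Application of Lempel--Ziv factorization to the approximation of grammar-based compression.
\emph{Theoret. Comput. Sci.} 302:211--222, 2003.

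\bibitem{SHB16}
R.~Sennrich, B.~Haddow, and A.~Birch.
Neural machine translation of rare words with subword units.
In \emph{ACL 2016}, 1715--1725.

\bibitem{SF26}
H.~Shibata and Y.~Fujie.
Sensitivity and size relationships of the Lempel--Ziv factorization.
arXiv:2608.03351, 2026.

\end{thebibliography}

\end{document}
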